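\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\ch}{\operatorname{ch}}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{EP}{Existence Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim}{Claim}

\title[Undecidability for vector bundles on toric varieties]{Flats, Steinberg Groups, and Undecidability for Vector Bundles on Toric Varieties}
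\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a finitely presented ring $A$, we construct a complete toric variety of dimension $21$ which carries a non-trivial vector bundle over an algebraically closed field exactly when $A$ has a non-zero finite dimensional representation over that field. We deduce that no algorithm decides whether a complete toric variety has a non-trivial vector bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Toric varieties owe much of their usefulness to the fact that questions about them tend to reduce to finite computations with a fan. Homological mirror symmetry is a case in point. For a smooth projective toric variety, Abouzaid \cite{Ab} matched line bundles with Lagrangian sections of the mirror torus fibration, both being classified by integral piecewise linear functions. Since line bundles generate the derived category of such a variety, this accounts for all coherent sheaves.

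The mirror correspondence has since been extended to arbitrary fans, in the language of constructible sheaves \cite{FLTZ,Ku}. In this generality sections are no longer enough, because a complete toric variety may have no non-trivial line bundle. The natural substitutes are vector bundles of higher rank, whose mirrors are expected to be Lagrangian multi-sections, see \cite{Su}. Before asking whether they generate anything, one must know whether there are any.

\begin{EP}[cf.\ \cite{Pa1,Cr}]
Given a complete fan, determine whether the corresponding toric variety admits a non-trivial vector bundle.
\end{EP}

This is the toric case of a basic question about proper schemes, which is closely tied to the resolution property \cite{To,MS}. For line bundles it is a problem in linear algebra. Payne \cite{Pa1} approached higher ranks through piecewise linear functions on branched covers of the fan, and found threefolds with no non-trivial equivariant bundle of rank at most three. Perling and Schr\"oer \cite{PS} proved that every complete toric threefold has non-trivial bundles, and gave a sufficient condition on the fan in higher dimensions. One might hope that a refinement of such conditions would solve the problem. We shall see that no computable condition can do so.

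\subsubsection*{Statement of results}
Throughout, $\Bbbk$ is an algebraically closed field of any characteristic. Given a variety $X$ over $\Bbbk$, let $r(X)$ be the least rank of a non-trivial vector bundle on $X$. Given an associative unital ring $A$, let $d(A,\Bbbk)$ be the least dimension of a non-zero finite dimensional module over $A\otimes\Bbbk$. Either number is $\infty$ if there is no such object.

\begin{thm}\label{main}
For every finitely presented ring $A$ there is a complete fan $\Sigma$ in $\bR^{21}$ whose toric variety $X_{\Sigma,\Bbbk}$ satisfies
\[ d(A,\Bbbk)\leq r(X_{\Sigma,\Bbbk})\leq 4\,d(A,\Bbbk) \]
for every $\Bbbk$. The upper bound is realised by an equivariant bundle. For each fixed number of generators, $\Sigma$ can be computed from the presentation of $A$.
\end{thm}

We emphasise that the lower bound concerns all vector bundles. They need not be equivariant, and nothing is assumed about their Chern classes.

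\begin{thm}\label{undecidable}
Fix $\Bbbk$. There is no algorithm which decides, given a complete fan in $\bR^{21}$, whether its toric variety has a non-trivial vector bundle. When such bundles exist, their least rank is not bounded by any computable function of the fan. The same holds for equivariant bundles.
\end{thm}
\begin{proof}
There is a finitely presented group $\Gamma$ for which no algorithm decides whether a word $w$ survives in some finite quotient, see \cite{Sl} and \cite[Theorem 2.1]{BW}. Let $A_w$ be obtained from $\bZ[\Gamma]$ by adjoining non-commuting variables $y_1,y_2,z_1,z_2$ subject to
\[ y_1(w-1)z_1+y_2(w-1)z_2=1 .\]
If $d(A_w,\Bbbk)$ is finite, then $w$ survives in a finitely generated linear group, hence in a finite quotient by Malcev's theorem. Conversely, if $w$ survives in a finite quotient, then the rank of $w-1$ on its regular representation is at least half the dimension, and the above equation can be solved in matrices. The first assertion now follows from Theorem \ref{main}. So does the second, since the existence of a module of given dimension can be decided using the Nullstellensatz.
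\end{proof}

Other choices of $A$ show that the answer to the Existence Problem is not a property of the fan alone. Taking $A=\bZ/p$, and then the Weyl algebra $\bZ\langle x,y\rangle/(xy-yx-1)$, we conclude

\begin{cor}
For each prime $p$ there is a complete fan whose toric variety has non-trivial vector bundles in characteristic $p$ and in no other. There is also a complete fan for which $p\leq r(X)\leq 4p$ in each characteristic $p>0$, while every vector bundle is trivial in characteristic $0$. \qed
\end{cor}

\begin{rem}
We have not tried to optimise the dimension. Nor do we address the decidability of the resolution property itself. The varieties of Theorem \ref{main} never have this property, as they contain complete subvarieties of positive dimension on which all bundles are trivial.
\end{rem}

The closest earlier result is Payne's theorem \cite{Pa2} that moduli spaces of rank three equivariant bundles on toric varieties satisfy Murphy's law. There the rank and the equivariant Chern class are fixed, so that non-emptiness is decidable. Undecidability for arrangements of subspaces with prescribed ratios of dimensions was proved by K\"uhne and Yashfe \cite{KY}, and the Weyl algebra appears in that context in \cite{KPY}. Since we cannot prescribe any dimensions, we use the Steinberg relations in place of the von Staudt constructions of those papers. The use of Bogomolov's inequality to rule out vector bundles, which we need in Appendix \ref{fivefold}, goes back to Voisin's work on complex tori \cite{Vo}.

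\section{Outline and discussion of the proof}

The proof consists of four translations:
\begin{enumerate}
\item Express modules over $A$ as solutions to a finite system of conditions on gradings of a vector space, which we call flats.
\item Express these solutions as equivariant bundles on a smooth projective toric variety $P$ of dimension $8$, subject to triviality conditions along certain strata.
\item Remove the assumption of equivariance, by passing to a toric variety $W$ of dimension $16$ which is fibred with fibre $P$.
\item Remove the conditions along strata, by passing to a complete toric variety $X$ of dimension $21$.
\end{enumerate}

Let us describe the idea behind each step.
\begin{enumerate}
\item Two flats which agree on a half-space differ by a unique unipotent element. Agreement on smaller cones imposes commutation relations among such elements, and finitely many of these relations present the Steinberg group of a free ring. This is Section \ref{flats}.
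\item By Klyachko's classification, an equivariant bundle is a piecewise flat family of filtrations. In Section \ref{toric=flats} we lay out the system of flats inside a fan.
\item In Section \ref{bundles=toric} we force a family of bundles on $P$ to be generically constant in two trivialisations of the fibration which differ by the torus action. Its general member is then equivariant, and the absence of certain nef divisors prevents a trivial bundle from jumping.
\item The conditions along strata hold for any bundle on $W$ which also comes from a second projective model $W^-$. We place $W$ and $W^-$ at the two ends of a fibration, as in a master space \cite{Th}. The usual fibre $\bP^1$ would contribute bundles of its own, so we replace it by a toric fivefold which has none. These constructions are in Section \ref{framework}, and the fivefold is in Appendix \ref{fivefold}.
\end{enumerate}

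All cones are rational polyhedral, and may contain lines unless they belong to a fan. We write $V(\tau)$ for the orbit closure associated to a cone $\tau$, and $U_K$ for the open toric subvariety associated to a union of cones $K$. A piecewise linear function $f$ corresponds to the divisor $\sum f(v_\rho)D_\rho$, so that nef divisors correspond to convex functions. We use the standard facts of toric geometry \cite{CLS} freely, as well as the following special case of the theorem of Biswas and dos Santos \cite{BdS} on separably rationally connected varieties.

\begin{thm}\label{rational_curves}
A vector bundle on a smooth projective toric variety is trivial if its pullback along every map from $\bP^1$ is trivial. \qed
\end{thm}

\section{The system of flats of a ring}\label{flats}

\subsection{Flats}
Let $E$ be a finite dimensional vector space over $\Bbbk$. Filtrations of $E$ are decreasing and indexed by $\bR$. The zero filtration is the one whose only jump is at $0$.

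\begin{defin}
A map $\phi$ from a subset of a real vector space to the set of filtrations of $E$ is {\bf flat} if there is a grading $E=\bigoplus E_\mu$ by linear forms, called its weights, such that
\[ \phi(v)^t=\bigoplus_{\mu(v)\geq t}E_\mu .\]
A {\bf flat} is a flat map defined on $\fa=\{a\in\bR^4 \,|\, \sum a_i=0\}$.
\end{defin}

A flat determines its grading. Fix a flat $\phi_*$, which also grades $\End(E)$. For a cone $\Phi\subset\fa^*$ containing no line, we have the unipotent group
\[ G_\Phi=1+\bigoplus_{\nu\in\Phi-\{0\}}\End(E)_\nu .\]

\begin{lem}\label{agree}
Let $g\in\GL(E)$. A flat agrees with $g\phi_*$ on the dual cone $\Phi^\vee$ if and only if it is of the form $gu\phi_*$ with $u\in G_\Phi$. The element $u$ is unique.
\end{lem}
\begin{proof}
We may assume $g=1$. Elements of $G_\Phi$ preserve $\phi_*(v)$ for $v\in\Phi^\vee$. Conversely, the restriction of a flat $\phi$ to $\Phi^\vee$ determines the subspaces
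\[ E_{\geq\mu}=\bigcap_{v\in\Phi^\vee}\phi(v)^{\mu(v)}=\bigoplus_{\nu\in\mu+\Phi}E_\nu .\]
If $\phi$ agrees with $\phi_*$ on $\Phi^\vee$, then their $\mu$-weight spaces are both complements in $E_{\geq\mu}$ to the sum of the $E_{\geq\nu}$ with $\nu-\mu\in\Phi-\{0\}$. The required $u$ is the unique map between these complements which induces the identity on the quotient.
\end{proof}

\begin{lem}\label{square}
Let $\Phi$ and $\Phi'$ be faces of a cone $\Psi$ containing no line, with $\Phi\cap\Phi'=\{0\}$. Let $g\in G_\Phi$, $g'\in G_{\Phi'}$, and $c\in G_\Psi$, where $c-1$ has no component in $\Phi\cup\Phi'$. There is a flat which agrees with $g\phi_*$ on $\Phi'^\vee$ and with $g'c\phi_*$ on $\Phi^\vee$ if and only if
\[ gg'=g'cg .\]
In this case the flat is $gg'\phi_*$.
\end{lem}
\begin{proof}
By Lemma \ref{agree}, such a flat amounts to elements $u\in G_\Phi$ and $u'\in G_{\Phi'}$ with $gu'=g'cu$. Discarding the components outside a face defines homomorphisms from $G_\Psi$ to $G_\Phi$ and to $G_{\Phi'}$. Applying them, we find $u=g$ and $u'=g'$.
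\end{proof}

\begin{defin}
A {\bf system of flats} consists of finitely many unknown flats $\phi_n$, indexed by {\bf nodes}, and finitely many conditions
\[ \phi_n(v)=\phi_{n'}(v') \]
with $n\neq n'$ and $v,v'$ non-zero rational vectors. We require that, in all conditions involving a given pair of nodes, $v'$ be obtained from $v$ by the same linear map.
\end{defin}

Since a flat satisfies $\phi(v+w)^t=\sum_s\phi(v)^s\cap\phi(w)^{t-s}$, the agreement of two flats on a cone can be imposed by conditions on its generators.

\subsection{The Steinberg relations}

\begin{prop}\label{system}
For every finitely presented ring $A$ there is a system of flats, with at least three nodes, which has the following properties over every $\Bbbk$:
\begin{enumerate}
\item An $A\otimes\Bbbk$-module of dimension $d>0$ gives a non-zero solution with rational weights on a vector space of dimension $4d$.
\item If there is a non-zero solution on $E$, then $d(A,\Bbbk)\leq\dim E$.
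\end{enumerate}
\end{prop}

Write $A=\Lambda/(f_1,\ldots,f_s)$, where $\Lambda=\bZ\langle x_1,\ldots,x_m\rangle$. The Steinberg group $\St_4(\Lambda)$ has generators $u_{ij}(x)$, for $x\in\Lambda$ and distinct $i,j\in\{1,2,3,4\}$, and relations
\begin{align}
[u_{ij}(x),u_{kl}(y)]&=1 && (j\neq k,\ i\neq l,\ (i,j)\neq(k,l)),\label{S1}\\
[u_{ij}(x),u_{jk}(y)]&=u_{ik}(xy) && (i\neq k),\label{S2}\\
u_{il}(x)u_{il}(y)&=u_{il}(x+y).\label{S3}
\end{align}
Krsti\'c and McCool proved that $\St_4$ of a finitely presented ring is a finitely presented group \cite[Theorem 3]{KM}. We may therefore fix a finite set $\cR$ of the above relations, depending only on $m$, with the following property: given any solution of $\cR$ in a group, there is a homomorphism from $\St_4(\Lambda)$ which agrees with it on the symbols $u_{ij}(x)$ for $x\in\{1,x_1,\ldots,x_m\}$. We enlarge $\cR$ by the relations which express each $u_{ij}(f_1),\ldots,u_{ij}(f_s)$ in terms of these symbols.

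Let $\alpha_{ij}=a_i-a_j\in\fa^*$, and write $G_{ij}$ for the group associated to the ray through $\alpha_{ij}$. Our system has a base node, with flat $\phi_*$. For each symbol $u_{ij}(x)$ which we use, it has a node required to agree with $\phi_*$ on the half-space $\alpha_{ij}\geq0$. By Lemma \ref{agree}, such a node is equivalent to an element of $G_{ij}$, which we denote by the same symbol. We impose the relations of $\cR$ by adding further nodes, using Lemma \ref{square}:
\begin{itemize}
\item For \eqref{S1}, take $\Phi$ and $\Phi'$ to be the rays through $\alpha_{ij}$ and $\alpha_{kl}$, and $c=1$. The new node represents the product of the two elements.
\item For \eqref{S2}, take $g=u_{ij}(x)$, $g'=u_{jk}(y)$, $c=u_{ik}(xy)$, and $\Psi=\cone(\alpha_{ij},\alpha_{jk})$. We first impose that $g'$ commute with $c$, which provides the node $g'c\phi_*$.
\item For \eqref{S3}, let $j,k$ be the remaining indices, and take
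\[ g=u_{ij}(x)u_{ik}(y),\qquad g'=u_{jl}(1)u_{kl}(1),\qquad c=u_{il}(x+y).\]
The cones $\Phi=\cone(\alpha_{ij},\alpha_{ik})$ and $\Phi'=\cone(\alpha_{jl},\alpha_{kl})$ are opposite faces of a cone over a square with centre $\alpha_{il}$. We impose the relations of types \eqref{S1} and \eqref{S2} between any two of the four factors of $g$ and $g'$, and require these factors to commute with $u_{il}(x)$ and $u_{il}(y)$. This provides nodes for $g$ and $g'$, and implies
\[ gg'=g'u_{il}(x)u_{il}(y)g.\]
Lemma \ref{square}, applied to $\Phi'$ and the ray through $\alpha_{il}$, provides a node for $g'c$. A final application imposes $gg'=g'cg$, and hence \eqref{S3}.
\end{itemize}
Next, we require the nodes of all $u_{ij}(f_1),\ldots,u_{ij}(f_s)$ to agree with $\phi_*$ everywhere. Finally, for $j=i+1$, we require
\begin{equation}\label{weyl}
\big(u_{ij}(1)\phi_*\big)(v)=\big(u_{ji}(1)\phi_*\big)(s_{ij}v)\qquad\text{whenever }\alpha_{ij}(v)\leq0,
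\end{equation}
where $s_{ij}$ exchanges the $i$th and $j$th coordinates.

\begin{proof}[Proof of Proposition \ref{system}]
Given a module $M$, we grade $E=M^4$ so that the $i$th summand has weight $a_i$, and let $u_{ij}(x)$ be the elementary matrix. All Steinberg relations hold. On the sum of the $i$th and $j$th summands, both sides of \eqref{weyl} place the diagonal at level $v_j$ and the quotient at level $v_i$, and they agree on the other summands. This proves (1).

Conversely, a solution gives a homomorphism $\St_4(\Lambda)\to\GL(E)$, and we now write $u_{ij}(x)$ for the images of the generators. The set of $x\in\Lambda$ such that $u_{ij}(x)\in G_{ij}$ for all $i\neq j$ is an additive group containing $1,x_1,\ldots,x_m$. It is closed under products, since the two ways of writing $u_{il}(xy)$ as a commutator show that this element lies in
\[ G_{\cone(\alpha_{ij},\alpha_{jl})}\cap G_{\cone(\alpha_{ik},\alpha_{kl})}=G_{il}.\]
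It is therefore all of $\Lambda$.

Suppose the homomorphism is trivial. Then \eqref{weyl} implies that each weight of $\phi_*$ is fixed by the symmetric group, hence vanishes. As every node is a translate of $\phi_*$ under $\GL(E)$, the solution is zero.

For a non-zero solution there is thus a least $t>0$ such that some $u_{ij}(x)$ has a non-zero component of weight $t\alpha_{ij}$. Denote these components by $e_{ij}(x)$. By minimality of $t$, Equation \eqref{S3} shows that $e_{ij}$ is additive. Comparing the components of weight $t\alpha_{ik}$ in $u_{ij}(x)u_{jk}(y)=u_{ik}(xy)u_{jk}(y)u_{ij}(x)$ similarly gives
\[ e_{ik}(xy)=e_{ij}(x)e_{jk}(y)-e_{jk}(y)e_{ij}(x).\]
Extend the maps $e_{ij}$ linearly to $\Lambda\otimes\Bbbk$. Their common kernel is then a proper two-sided ideal containing $f_1,\ldots,f_s$. Its codimension is at most $(\dim E)^2$, because the $e_{ij}$ take values in distinct weight spaces of $\End(E)$. A simple module over the quotient has dimension at most $\dim E$.
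\end{proof}

\section{General framework}\label{framework}

\subsection{Equivariant bundles}
We recall Klyachko's classification \cite{Kl}, in the form given in \cite{Pa1,KaM}. An equivariant bundle on a toric variety, with fibre $E$ at the identity, is the same as a map $\phi$ from the support of the fan to the filtrations of $E$ which is flat, with integral weights, on each cone. The weights on a maximal cone are those of the fibre at the corresponding fixed point. On a smooth fan, $\phi$ is specified by integral filtrations at the generators of the rays, subject to the condition that those belonging to a cone are split by a common basis. If $\phi$ is flat on a union $K$ of maximal cones, then the bundle is trivial on $U_K$. We need the following converse, which is a relative version of \cite[Theorem 6.4]{HMP}.

\begin{lem}\label{local_flat}
Let $K$ be a convex cone of full dimension which is a union of cones of the fan. If an equivariant bundle is trivial on $V(\tau)$ for every wall $\tau$ meeting the interior of $K$, then $\phi$ is flat on $K$.
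\end{lem}
\begin{proof}
The weights at the two ends of each such curve agree, so they are the same on all maximal cones in $K$. Choose $v$ in the interior of one of these cones so that distinct weights take distinct values at $v$. Let $\mu$ be the largest, and pick $0\neq s\in\phi(v)^{\mu(v)}$. On each cone, the function
\[ f(x)=\max\{t \,|\, s\in\phi(x)^t\}\]
is the minimum of some of the weights. On a refinement on which $f$ is linear, it is the support function of the line subbundle generated by $s$. This subbundle has non-positive degree on every curve on which the bundle is trivial, so $f$ is concave on $K$. Every linear piece $\nu$ of $f$ therefore satisfies $\nu(v)\geq f(v)=\mu(v)$, which forces $f=\mu$.

It follows that $s$ generates a trivial line subbundle over $U_K$. The quotient again satisfies the hypothesis, so by induction it is a sum of characters. The extension splits because $H^1(U_K,\cO)=0$ for convex $K$.
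\end{proof}

The next lemma will be used to produce cones of full dimension.

\begin{lem}\label{thicken}
Let $K_a$ be finitely many cones of dimension at most $3$ in $\bR^8$. There are rational bases $Z_a$ of complements to their spans such that the cones $K_a^+=K_a+\cone(Z_a)$ satisfy $K_a^+\cap K_b^+=K_a\cap K_b$ for $a\neq b$.
\end{lem}
\begin{proof}
Choose generic vectors $z_a$. Since $K_a$ and $K_b$ span a subspace of codimension at least $2$, there is a linear form which vanishes on both, is positive at $z_a$, and is negative at $z_b$. It suffices to take all the elements of $Z_a$ close to $z_a$.
\end{proof}

Recall also that, given finitely many cones, there is a smooth projective fan in which each of them is a union of cones. One resolves the fan of a suitable hyperplane arrangement.

\subsection{Imposing conditions along strata}

\begin{defin}
Let $W$ and $W^-$ be complete toric varieties with the same torus. A vector bundle on $W$ is {\bf shared} with $W^-$ if its pullback to a common refinement is isomorphic to the pullback of a bundle on $W^-$.
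\end{defin}

The choice of refinement is irrelevant, since pullback along a proper birational map of normal varieties is fully faithful on vector bundles.

Let $W$ be a projective toric variety, and let $\tau_j$ be distinct non-zero cones of its fan. Suppose that we are given toric morphisms $g_j\co V(\tau_j)\to V_j'$ onto projective toric varieties, induced by surjections of lattices. For each $j$ and each maximal cone of $V'_j$, we call the union of the cones which contain $\tau_j$ and map into this maximal cone a {\bf region}.

\begin{lem}\label{bump}
There is a projective toric variety $W^-$ such that
\begin{enumerate}
\item every bundle on $W$ which is shared with $W^-$ restricts on $V(\tau_j)$ to a pullback from $V'_j$, and
\item every cone of $W^-$ lies in a cone of $W$ or in a region.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a rational vector $w_j$ in the relative interior of $\tau_j$, and let $\psi$ be a strictly convex function on a refinement in which each $w_j$ spans a ray. There is a linear form $\ell_j$ such that $\psi-\ell_j$ is non-negative and vanishes exactly on this ray. Let $\psi_j$ be the pullback of a strictly convex function on the fan of $V_j'$. It is invariant under translation by $w_j$, so after rescaling it we may assume $|\psi_j|\leq\frac12(\psi-\ell_j)$. Choose a linear form $m_j$ with $m_j(w_j)>0$, and set
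\[ \chi_j=\ell_j+\psi_j+\epsilon m_j,\qquad \psi^-=\max(\psi,\chi_1,\chi_2,\ldots).\]
The set $\{\chi_j\geq\psi\}$ is contained in $\{\psi-\ell_j\leq2\epsilon m_j\}$. For small rational $\epsilon>0$ these sets are therefore small conical neighbourhoods of the rays through the $w_j$. In particular, they meet only at the origin, and the $j$th one is covered by the cones containing $\tau_j$.

Let $W^-$ be given by the domains of linearity of the convex function $\psi^-$. Each of these lies either in a domain of $\psi$, or in the intersection of $\{\chi_j\geq\psi\}$ with a domain of $\chi_j$. This proves (2).

Near $w_j$ we have $\psi^-=\chi_j$, so the smallest cone of $W^-$ containing $w_j$ has orbit closure $V'_j$. Let $D$ be the divisor of $w_j$ on a common refinement. Its map to $W^-$ is the composite $D\to V(\tau_j)\to V'_j$, so a shared bundle restricts on $D$ to a pullback from $V_j'$. The direct image of $\cO_D$ on $V(\tau_j)$ is the structure sheaf, and (1) follows from the projection formula.
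\end{proof}

\subsection{Joining two toric varieties}
We shall use the following building block, which is constructed in Appendix \ref{fivefold}.

\begin{prop}\label{F}
There is a complete fan in $\bR^5$ whose toric variety $F$ has only trivial vector bundles, over every $\Bbbk$.
\end{prop}

\begin{lem}\label{join}
Let $W^+$ and $W^-$ be projective toric varieties of dimension $n$ with the same torus. There is a complete toric variety $X$ of dimension $n+5$ such that
\begin{enumerate}
\item a non-trivial bundle on $X$ gives a non-trivial bundle of the same rank on $W^+$ which is shared with $W^-$, and
\item a non-trivial equivariant bundle on $W^+$, whose map $\phi$ is also flat on the cones of $W^-$, gives a non-trivial equivariant bundle of the same rank on $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\psi^\pm$ be integral strictly convex functions on the fans $\Sigma^\pm$, and set $h=\psi^--\psi^+$. Let $\Sigma^1$ be the fan of intersections of their cones, with toric variety $W^1$. Choose a lattice vector $\lambda\in\bR^5$ such that $\pm\lambda$ lie in the interiors of maximal cones $\nu^\pm$ of $F$, and write
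\[ [\sigma,\nu]=\{(x,y)\in\bR^n\times\bR^5 \,|\, x\in\sigma,\ y-h(x)\lambda\in\nu\}.\]
The cones $[\sigma,\nu]$, with $\sigma\in\Sigma^1$ and $\nu$ a cone of $F$, define a locally trivial fibration $\tilde X\to W^1$ with fibre $F$.

The function $h$ is convex on the cones of $\Sigma^+$ and concave on those of $\Sigma^-$. For $\sigma\in\Sigma^\pm$, the set $[\sigma,\nu^\pm]$ is therefore cut out of $\sigma\times\bR^5$ by the inequalities
\[ m(y)\geq m(\lambda)\ell(x),\]
where $m$ runs over the inward facet normals of $\nu^\pm$ and $\ell$ over the linear pieces of $h|_\sigma$. It is a cone containing no line. Its faces are the $[\sigma',\nu^\pm]$ with $\sigma'$ a face of $\sigma$, and the $[\sigma',\nu']$ with $\nu'$ a proper face of $\nu^\pm$ and $\sigma'\subset\sigma$ a cone of $\Sigma^1$. We thus obtain a complete fan by using $\Sigma^\pm$ in place of $\Sigma^1$ whenever $\nu=\nu^\pm$. Let $X$ be its toric variety. The birational map $\tilde X\to X$ contracts the two sections associated to $\nu^\pm$ along $W^1\to W^\pm$.

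The pullback to $\tilde X$ of a bundle on $X$ is trivial on every fibre by Proposition \ref{F}. Since $H^1(F,\cO)=0$, it is the pullback of a bundle on $W^1$. Restricting to the two sections, we see that the latter comes from both $W^+$ and $W^-$. If it is trivial, so is the original bundle, which proves (1). For (2), the map $(x,y)\mapsto\phi(x)$ is flat on every cone of $X$, and the resulting bundle restricts on $W^+\subset X$ to the given one.
\end{proof}

\section{Proof of the main theorem: Flats = Equivariant bundles}\label{toric=flats}

Fix the system of flats of Proposition \ref{system}. Consider the vector space which has a summand $\fa_n\cong\fa$ for each node, and an additional basis vector $z$ for each condition. To the condition $\phi_n(v)=\phi_{n'}(v')$ we associate the three dimensional cone
\[ L=\cone(v,v',z,z'),\qquad v\in\fa_n,\quad v'\in\fa_{n'},\quad z'=z+v-v'.\]
Let $\{K_a\}$ be the collection of all the $\fa_n$ and all the $L$. A generic rational projection to $\bR^8$ is injective on the span of any two of them, so we may regard them as cones in $\bR^8$ without changing their intersections. We may also assume that the $\fa_n$ span $\bR^8$.

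Let $K_a^+$ be as in Lemma \ref{thicken}, and call their union the {\bf core}. We call the vectors $z$, $z'$, and the elements of the sets $Z_a$ {\bf auxiliary}. Each auxiliary vector belongs to only one of the cones $K_a^+$, and lies on its boundary. It therefore lies on the boundary of the core.

Choose a smooth projective fan $\Delta_0$ in which each $K^+_a$ is a union of cones and each auxiliary vector spans a ray. Let $\Delta_1$ be its barycentric subdivision, and let $P$ be the smooth projective toric variety given by the barycentric subdivision of $\Delta_1$. In both subdivisions, the rays of a cone which lie in the core span a face contained in some $K_a^+$.

\begin{defin}
A {\bf marked curve} of $P$ is a curve $V(\tau)$, where $\tau$ is a wall meeting the interior of some $K_a^+$. A ray is {\bf null} if it is spanned by an auxiliary vector or is not in the core. A {\bf marked point} is the fixed point of a maximal cone all of whose rays are null.
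\end{defin}

\begin{lem}\label{null}
Every null ray belongs to the cone of a marked point.
\end{lem}
\begin{proof}
Rays of $P$ correspond to cones of $\Delta_1$, and maximal cones to complete flags. A cone of $\Delta_1$ which is not in the core has a ray which is not in the core, and we take a flag which starts with this ray and passes through the given cone. An auxiliary ray lies on the boundary of the core, so it is a face of a two dimensional cone of $\Delta_1$ which is not in the core. We take a flag starting with these two cones.
\end{proof}

\begin{prop}\label{P}
The variety $P$ has the following properties:
\begin{enumerate}
\item A non-zero solution on $E$ with rational weights gives a non-trivial equivariant bundle with fibre $E$, whose map $\phi$ is flat on each $K_a^+$ and zero on the cones of the marked points.
\item A non-trivial equivariant bundle with fibre $E$, which is trivial on the marked curves and has zero weights at the marked points, gives a non-zero solution on $E$.
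\item A nef divisor of degree $0$ on all marked curves is numerically trivial.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We set $\phi=\phi_n$ on $\fa_n$. On $L$ we set $\phi(x)=\phi_n(\ell(x)v)$, where $\ell$ is the linear form equal to $1$ at $v,v'$ and to $0$ at $z,z'$. Two distinct cones $L$ can only meet along their faces $\cone(v,v')$. They share more than a ray only if they involve the same nodes and proportional pairs of vectors, so these definitions agree on intersections. We extend $\phi$ to $K_a^+$ by projecting along $Z_a$, and assign the zero filtration to the rays outside the core. The non-zero filtrations on the rays of any cone come from a single $K_a^+$, so they have a common splitting. After rescaling to clear denominators, we obtain an equivariant bundle. It is non-trivial because its weights vanish at some fixed points but not at all of them.

(2) By Lemma \ref{local_flat}, $\phi$ is flat on each $K_a^+$, and by Lemma \ref{null} it is zero on the null rays. Each weight on $L$ vanishes at $z$ and $z'$, hence takes the same value at $v$ and $v'$. The restrictions of $\phi$ to the subspaces $\fa_n$ therefore solve the system. If this solution were zero, then $\phi$ would vanish on generators of each $K^+_a$, hence on the core and on every ray, and the bundle would be trivial.

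(3) The corresponding convex function $f$ is linear on each $\fa_n$. The vectors satisfying $f(v)+f(-v)=0$ form a subspace on which $f$ is linear, and the $\fa_n$ span $\bR^8$.
\end{proof}

\section{Proof of the main theorem: Equivariant bundles = Bundles}\label{bundles=toric}

\subsection{A twisted product}
Let $v_1,\ldots,v_{16}\in\bZ^8$ be primitive vectors spanning distinct lines, such that the first eight, and also the last eight, form a basis of $\bR^8$. By Lemma \ref{thicken} there are cones $J_j$ of full dimension, with lineality space $\bR v_j$, any two of which meet only at the origin. Let $B$ be a smooth projective toric variety for which each $J_j$ is a union of cones. By prescribing values on the rays, we obtain an integral map $\beta\co\bR^8\to\bR^8$, linear on the cones of $B$, such that
\[ \beta(y)=0\ \text{ on }J_1,\ldots,J_8,\qquad \beta(y)=y\ \text{ on }J_9,\ldots,J_{16}.\]
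The cones $\{(x,y) \,|\, x-\beta(y)\in\sigma,\ y\in\kappa\}$, for $\sigma$ a cone of $P$ and $\kappa$ a cone of $B$, define a smooth projective toric variety $W$. It is a locally trivial fibration over $B$ with fibre $P$. Over $U_{J_j}$ it is identified with $P\times U_{J_j}$ by the lattice map $(x,y)\mapsto(x-\beta(y),y)$.

We consider the following conditions on a vector bundle $\cE$ on $W$:
\begin{enumerate}
\item[(a)] For each marked curve, the restriction of $\cE$ to the corresponding $\bP^1$-bundle over $B$ is pulled back from $B$.
\item[(b)] For each marked point, the restriction of $\cE$ to the corresponding section is trivial.
\item[(c)] For each cone $\kappa$ of $B$ meeting the interior of some $J_j$, the restriction of $\cE$ to $P\times V(\kappa)$ is pulled back from $P$.
\end{enumerate}
These are conditions of the kind considered in Lemma \ref{bump}, along distinct strata.

\subsection{Recovering the torus action}

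\begin{prop}\label{equivariance}
If $\cE$ is a non-trivial bundle on $W$ satisfying {\rm (a)--(c)}, then its restriction to a general fibre $P$ is non-trivial, and admits an equivariant structure with zero weights at the marked points.
\end{prop}
\begin{proof}
We identify the tori of $P$ and $B$, and denote them by $T$. The coordinates $(x,y)$ identify the part of $W$ over $T\subset B$ with $P\times T$. Write $\cE_z$ for the restriction of $\cE$ to $P\times\{z\}$. In the trivialisation over $U_{J_j}$, this restriction is $\cE_z$ if $j\leq8$ and $z^*\cE_z$ if $j>8$. Fixing trivialisations in (b), we regard all these bundles as framed at the marked points.

\begin{claim}
For $j\leq 8$, the framed isomorphism class of $\cE_z$ is constant along a general orbit of the one-parameter subgroup $v_j$. For $j>8$, the same holds for $z^*\cE_z$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $S$ be the affine toric variety of the cone $J_j/\bR v_j$. The morphism $U_{J_j}\to S$ is projective. Its fibres over the torus of $S$ are the closures of the orbits of $v_j$, which are copies of $\bP^1$. Its fibre over the fixed point $0\in S$ is the union of the subvarieties $V(\kappa)$ with $\kappa$ meeting the interior of $J_j$. By (c), both $\cE$ and its dual are nef on the fibres of
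\[ P\times U_{J_j}\to P\times S\]
over $P\times\{0\}$. Since $P$ is proper, every point of $P\times S$ lying over the generic point of $S$ specialises to a point of $P\times\{0\}$. Nefness is preserved under generisation, so $\cE$ is trivial on the fibres over all such points. For a general orbit closure $\bP^1$, the restriction of $\cE$ to $P\times\bP^1$ is therefore pulled back from $P$. The resulting isomorphisms respect the framings, because two trivialisations of a bundle on $\bP^1$ differ by a constant matrix.
\end{proof}

Since $v_1,\ldots,v_8$ form a basis, the framed class of $\cE_z$ is constant on a dense open subset of $T$, and so is that of $z^*\cE_z$. Fix a general point $z$. We conclude that $t^*\cE_z\cong\cE_z$, as framed bundles, for general $t\in T$, and hence for all $t$.

We now argue as in \cite[Section 1.2]{Kl}. The pairs consisting of an element $t$ and such an isomorphism form an affine algebraic group. It is an extension of $T$ by the group of framed automorphisms of $\cE_z$, which is open in an affine space, hence smooth and connected. A maximal torus of the extension maps onto $T$, with kernel a torus \cite[A.2.7 and A.2.8]{CGP}. This map therefore splits, and a splitting is an equivariant structure which acts trivially on the fibres at the marked points.

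It remains to show that $\cE$ is trivial if the general $\cE_z$ is trivial. Given $b\in B$, choose a smooth curve mapping to $B$ which passes through $b$ and a general point, and let $R$ be its local ring at a point over $b$. We obtain a bundle $\cE_R$ on $P\times\operatorname{Spec}R$ which is trivial on the generic fibre, hence an exact sequence
\[ 0\to\cE_R\to\cO^{\oplus r}\to\cQ\to0,\]
where $\cQ$ is an iterated extension of sheaves $\cQ_i$ on the special fibre. Set $D=\sum c_1(\cQ_i)$. For any $f\co\bP^1\to P$, the vanishing of the cohomology of $\cO_{\bP^1}(-1)$ gives
\[ \operatorname{length}H^1\big(\bP^1_R,f^*\cE_R(-1)\big)=\sum_i\chi\big(\bP^1,Lf^*\cQ_i(-1)\big)=\deg f^*D .\]
As $f^*\cE_b$ has degree $0$, the left hand side vanishes exactly when $f^*\cE_b$ is trivial. Thus $D$ is nef, and by (a) it has degree $0$ on the marked curves. Part (3) of Proposition \ref{P} implies that $D$ is numerically trivial, so $\cE_b$ is trivial by Theorem \ref{rational_curves}. Since this holds for every $b$, the bundle $\cE$ is pulled back from $B$, and it is trivial by (b).
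\end{proof}

We are now ready to give the
\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{bump} to the conditions (a)--(c) to obtain $W^-$, and Lemma \ref{join} to $W^+=W$ and $W^-$ to obtain $X$, which has dimension $16+5=21$. None of the fans depend on $\Bbbk$. Once the initial set $\cR$ and the fan of $F$ are fixed, every choice we made is a choice of rational data subject to decidable conditions, and so can be found by search.

A non-trivial bundle of rank $r$ on $X$ gives a non-trivial bundle on $W$ which is shared with $W^-$, and which therefore satisfies (a)--(c). By Proposition \ref{equivariance} and part (2) of Proposition \ref{P}, the system of flats has a non-zero solution of dimension $r$. Proposition \ref{system} gives $d(A,\Bbbk)\leq r$.

Conversely, a module of dimension $d$ gives a non-trivial equivariant bundle of rank $4d$ on $P$, with map $\phi$ as in part (1) of Proposition \ref{P}. The map $(x,y)\mapsto\phi(x-\beta(y))$ defines a non-trivial equivariant bundle on $W$. It is flat on each region:
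\begin{itemize}
\item In a region of type (a), $y$ lies in one cone of $B$ and $x-\beta(y)$ in one $K_a^+$.
\item In a region of type (b), $x-\beta(y)$ lies in a cone on which $\phi$ is zero.
\item In a region of type (c), $y$ lies in one $J_j$, on which $\beta$ is linear, and $x-\beta(y)$ lies in one cone of $P$.
\end{itemize}
It is therefore flat on the cones of $W^-$, and Lemma \ref{join} gives a non-trivial equivariant bundle of rank $4d$ on $X$.
\end{proof}

\appendix
\section{The fivefold $F$}\label{fivefold}

In this Appendix we prove Proposition \ref{F}.

\subsection{A consequence of Bogomolov's inequality}
Let $Y$ be a simplicial projective toric variety of dimension $n$ with an ample class $H$. By the Hodge index theorem, the form $q(D,D')=D\cdot D'\cdot H^{n-2}$ on $N^1(Y)_\bR$ is non-degenerate with one positive direction.

\begin{defin}
A linear form $C$ on $N^1(Y)_\bR$ is {\bf timelike} for $H$ if $C=q(G,\_)$ with $q(G,G)>0$ and $q(G,H)>0$.
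\end{defin}

For such a class $G$, we have
\begin{equation}\label{energy}
q(G,H)\,q(\xi,\xi)<2\,q(G,\xi)\,q(H,\xi)\qquad\text{for all }\xi\neq0 .
\end{equation}
Indeed, choose a plane containing $G$ and $H$. On its orthogonal complement $q$ is negative definite. On the plane there are coordinates in which $q(\xi,\xi)=2xy$ and in which $G=(g_1,g_2)$ and $H=(h_1,h_2)$ have positive entries, and the difference of the two sides is $2g_2h_2x^2+2g_1h_1y^2$.

When $Y$ is smooth, we use the following facts about slope stability with respect to $H$. In characteristic $0$, strong semistability means semistability, and no Frobenius pullback is taken.
\begin{itemize}
\item A sufficiently high Frobenius pullback of a vector bundle has a Harder--Narasimhan filtration with strongly semistable quotients \cite[Theorem 2.7]{La1}.
\item A strongly semistable torsion free sheaf of rank $r$ satisfies Bogomolov's inequality $2r\ch_2\cdot H^{n-2}\leq c_1^2\cdot H^{n-2}$ \cite[Theorem 3.2]{La1}.
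\item If a strongly semistable bundle has $c_1\cdot H^{n-1}=\ch_2\cdot H^{n-2}=0$, then it and its dual are nef, see \cite[Corollary 3.10]{Si} and \cite[Theorem 4.1 and Section 5]{La2}. By Theorem \ref{rational_curves}, it is then trivial.
\end{itemize}

\begin{prop}\label{criterion}
Let $F$ be a complete toric variety whose Chow group $A_2(F)_\bQ$ vanishes, and let $\pi\co Y\to F$ be a smooth projective toric resolution. Let $a_i,b_i,w_i$ span rays of $Y$, where $a_i+b_i=\epsilon w_i$ with $\epsilon>0$, and where $a_i$ and $b_i$ lie in a common cone of $F$. If
\[ C(f)=\sum_i\big(f(a_i)+f(b_i)-\epsilon f(w_i)\big)\]
is timelike for some ample class $H$, then every vector bundle $\cE$ on $F$ is trivial.
\end{prop}
\begin{proof}
We first show that $C(c_1(\cF))\leq0$ for every saturated subsheaf $\cF\subset\pi^*\cE$. Let $f$ be a support function for $\det(\cF)^{-1}$, and let $\sigma$ be a cone of $F$ containing $a_i$ and $b_i$. There is a map from an exterior power of $\pi^*\cE^\vee$ to $\det(\cF)^{-1}$ which is surjective in codimension $1$. Since $U_\sigma$ is affine, $\det(\cF)^{-1}$ has a section over $\pi^{-1}(U_\sigma)$ which does not vanish along the divisor of $w_i$. One of its monomial terms has the same property. Hence there is a linear form $m$ such that $f+m$ is non-negative at $a_i$ and $b_i$ and vanishes at $w_i$. The $i$th term of $C(f)$ is therefore non-negative, as required.

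By the projection formula, $c_1^2\cdot H^{n-2}$ and $\ch_2\cdot H^{n-2}$ vanish for $\pi^*\cE$. The support function of $c_1(\pi^*\cE)$ is linear on the cones of $F$, so this class lies in the kernel of $C$. As $q$ is negative definite on this kernel, $c_1(\pi^*\cE)=0$.

It now suffices to prove that $\pi^*\cE$ is strongly semistable. Replacing $\cE$ by a Frobenius pullback, we may assume that the Harder--Narasimhan filtration $\cF_1\subset\cdots\subset\cF_l$ of $\pi^*\cE$ has strongly semistable quotients. Let $r_j$ be their ranks and $r_j\xi_j$ their first Chern classes, so that the slopes $t_j=q(H,\xi_j)$ are strictly decreasing. Bogomolov's inequality gives $\sum r_jq(\xi_j,\xi_j)\geq0$. If $l>1$, then \eqref{energy} and summation by parts yield
\[ 0<\sum_j r_jt_jC(\xi_j)=\sum_{j<l}(t_j-t_{j+1})\,C(c_1(\cF_j))\leq0,\]
which is absurd.
\end{proof}

\begin{lem}\label{stellar}
Let $\pi\co Y'\to Y$ be a stellar subdivision of a simplicial projective toric variety. If $C$ is timelike for some ample class on $Y$, then $C\circ\pi_*$ is timelike for some ample class on $Y'$.
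\end{lem}
\begin{proof}
Let $Z$ be the exceptional divisor and $c\geq2$ the codimension of its image. The class $H_\delta=\pi^*H-\delta Z$ is ample for small $\delta>0$; let $q_\delta$ be its form. A product of $Z^j$ with $n-j$ pulled back divisors vanishes for $0<j<c$, while $Z^c\cdot\pi^*H^{n-c}\neq0$. Hence
\[ q_\delta(Z,Z)=\gamma\delta^{c-2}+O(\delta^{c-1}),\qquad q_\delta(Z,\pi^*D)=O(\delta^{c-1}),\]
with $\gamma\neq0$. The class $G_\delta=\pi^*G'+sZ$ which represents $C\circ\pi_*$ is determined by the equations
\[ q_\delta(G_\delta,\pi^*D)=C(D),\qquad\delta^{2-c}q_\delta(G_\delta,Z)=0 .\]
As $\delta\to0$, this linear system converges to the non-degenerate system $q(G',\_)=C$, $\gamma s=0$. Thus $G'\to G$, and $q_\delta(G_\delta,G_\delta)=C(G')$ is positive for small $\delta$. Finally, $q_\delta(G_\delta,H_\delta)=C(H)>0$.
\end{proof}

\subsection{The fan}
Indices are now taken modulo $5$. Let $a_0,\ldots,a_4$ be the standard basis of $\bR^5$. For small rational $\epsilon\geq0$, define $b_i$ and $w_i$ by
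\begin{equation}\label{relations}
a_i+b_i=\epsilon w_i,\qquad w_i=a_{i+1}+b_{i+2}.
\end{equation}
The $32$ cones generated by one vector from each pair $\{a_i,b_i\}$ define a simplicial projective toric variety $Y_\epsilon$, since they are a small deformation of the fan of $Y_0=(\bP^1)^5$. We describe divisors by their values at the chosen generators of the rays. With this convention, intersection numbers vary continuously with $\epsilon$.

Let $\epsilon>0$, and consider the twelve sets obtained by cyclic shifts of the indices from
\begin{gather*}
\{a_0,a_1,a_2,a_3,a_4\},\qquad\{b_0,b_1,b_2,b_3,b_4\},\\
\{a_0,b_1,b_2,b_3,a_4,b_4\},\qquad\{a_0,b_1,a_2,b_2,a_3,a_4,b_4\}.
\end{gather*}
The generators of each of the $32=1+1+5\cdot2+5\cdot4$ maximal cones of $Y_\epsilon$ lie in exactly one of these sets. By inspection, each of these sets $I$ satisfies
\begin{equation}\label{saturated}
\{a_i,b_i\}\subset I\iff\{a_{i+1},b_{i+2}\}\subset I .
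\end{equation}

\begin{lem}
The twelve cones $\cone(I)$ are the maximal cones of a complete fan which is refined by that of $Y_\epsilon$.
\end{lem}
\begin{proof}
Write a point of $\cone(I)$ as a non-negative combination of elements of $I$ with the least sum of coefficients. By \eqref{relations} and \eqref{saturated}, it does not involve both $a_i$ and $b_i$ for any $i$. Hence $\cone(I)$ is the union of the cones of $Y_\epsilon$ with generators in $I$, and $\cone(I)\cap\cone(I')=\cone(I\cap I')$.

Let $I''$ be either $I\cap I'$ or the empty set, so that $I''$ also satisfies \eqref{saturated}. It remains to find a linear form which is non-negative on $I$ and vanishes exactly on $I''$. By a dimension count, the only linear relations among elements of $I$ are the equations \eqref{relations} for the pairs contained in $I$. We assign the values $0$ or $1$ to the unpaired elements as required, and then treat the pairs, taking $\{a_4,b_4\}$ before $\{a_2,b_2\}$ in the last of the displayed sets. The sum of the two values on a pair is prescribed by earlier choices. By \eqref{saturated}, it vanishes exactly when both elements lie in $I''$, and otherwise we divide it equally among those which do not.
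\end{proof}

\begin{proof}[Proof of Proposition \ref{F}]
Let $F$ be the toric variety of this fan. We check the hypotheses of Proposition \ref{criterion} for small $\epsilon$.

Each of the ten pairs of indices can be written as $\{i,j\}$ with $j\in\{i+3,i+4\}$. Let $l$ be the other element of $\{i+3,i+4\}$, and consider the surface $S_{ij}\subset Y_\epsilon$ given by $\cone(a_{i+1},b_{i+2},a_l)$. The smallest cone of $F$ containing these three vectors contains $w_i$, hence also $a_i$ and $b_i$ by \eqref{relations} and \eqref{saturated}. It has dimension at least $4$, so $S_{ij}$ is contracted in $F$. At $\epsilon=0$, the $S_{ij}$ are the coordinate surfaces of $(\bP^1)^5$, and pair non-degenerately with the products of the divisors of $a_i$ and $a_j$. By continuity, they form a basis of the ten dimensional space $A_2(Y_\epsilon)_\bQ$. Since this space surjects onto $A_2(F)_\bQ$, the latter vanishes.

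At $\epsilon=0$, the form $C(f)=\sum(f(a_i)+f(b_i))$ on $Y_0$ is a positive multiple of $H^4$ for $H=\cO(1,\ldots,1)$, and is therefore timelike. Let $Y_\epsilon'$ be obtained from $Y_\epsilon$ by stellar subdivision at $w_0,\ldots,w_4$. By Lemma \ref{stellar}, $C$ is timelike for some ample class on $Y_0'$. Ampleness and being timelike are open conditions, so the form $C$ of Proposition \ref{criterion} is timelike on $Y'_\epsilon$ for small $\epsilon$. We fix such an $\epsilon$ and resolve $Y'_\epsilon$ by stellar subdivisions, applying Lemma \ref{stellar} at each step. Each pair $\{a_i,b_i\}$ lies in a cone of $F$ by construction, so Proposition \ref{criterion} applies.
\end{proof}

\end{document}
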